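\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{definition}{Definition}
\newcommand{\mf}{\mathfrak}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Hc}{\mathcal H}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ddb}{\partial\overline\partial}

\begin{document}

\title{On compact symmetric spaces with\\ orthogonal complex structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all complex structures compatible with the metric of a compact Riemannian symmetric space. The answer was known for inner symmetric spaces, by Burstall, Mu\v{s}karov, Grantcharov and Rawnsley, and for flat tori, by Wang, Yau and Zheng. We show that a product of a flat torus and simply connected irreducible symmetric spaces of compact type carries such a structure exactly when its dimension is even and each irreducible factor is Hermitian symmetric, an odd dimensional sphere, or a simple Lie group. Every such structure is a torus fibration built from explicit holomorphic data. In particular, on a compact simple Lie group with a bi-invariant metric, every orthogonal complex structure is left or right invariant.
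\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An integrable almost complex structure $J$ on a Riemannian manifold is called an \emph{orthogonal complex structure} if it makes the metric Hermitian; see Salamon's survey \cite{Sal}. For symmetric metrics the basic problem is the following.

\begin{question}\label{Q}
Which compact Riemannian symmetric spaces admit orthogonal complex structures, and what are all of these structures?
\end{question}

Every compact symmetric space is finitely covered by a Riemannian product
\begin{equation}\label{prod}
M=M_0\times M_1\times\cdots\times M_m ,
\end{equation}
where $M_0$ is a flat torus, possibly a point, and $M_i=G_i/K_i$ for $i\geq1$ is simply connected, irreducible and of compact type. The factor $M_i$ is \emph{inner} if $G_i$ and $K_i$ have the same rank, and \emph{outer} otherwise.

For inner spaces, Question \ref{Q} was answered in 1993 by Burstall, Mu\v{s}karov, Grantcharov and Rawnsley \cite{BMGR}: an inner symmetric space of compact type with an orthogonal complex structure $J$ is Hermitian symmetric, and $J$ is invariant. This includes the theorem on the round $S^6$ proved in \cite{LeB}.

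For flat tori, Borisov, Salamon and Viaclovsky \cite{BSV} found non-K\"ahler examples by a warping construction. The classification is due to Khan, Yang and Zheng \cite{KYZ} in real dimension six, and to Wang, Yau and Zheng \cite{WYaZ} in general.

For outer spaces there are the classical examples of Calabi and Eckmann \cite{CE} on products of odd spheres, and of Samelson \cite{Sam} on compact Lie groups. The case of $S^1\times S^3$ is covered by Pontecorvo \cite{Pon}. We know of no general result, even for simple Lie groups. The argument of \cite{BMGR} embeds $M$ holomorphically in a flag manifold, which is impossible when an outer factor is present.

The purpose of this article is to answer Question \ref{Q} for all products \eqref{prod}.

\begin{theorem}\label{T1}
The space $M$ in \eqref{prod} admits an orthogonal complex structure if and only if its dimension is even and each of $M_1,\ldots,M_m$ is a Hermitian symmetric space, an odd dimensional sphere, or a compact simple Lie group.
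\end{theorem}

Each of these three kinds of factor has a family of \emph{standard fibrations} $h_p:M_i\to S_p$, with $p$ in a compact complex manifold $P_i$.
\begin{itemize}
\item[(a)] If $M_i$ is Hermitian symmetric, $P_i$ consists of the two invariant complex structures, $S_p=(M_i,p)$, and $h_p$ is the identity.
\item[(b)] If $M_i=S^{2k+1}$ with $k\geq2$, $P_i$ is the set of maximal isotropic subspaces $N\subset\C^{2k+2}$, $S_N$ is the space of hyperplanes in $N$, and $h_N(x)=N\cap x^\perp$. These are the Hopf fibrations.
\item[(c)] If $M_i=U$ is a simple group with full flag manifold $F$, then $P_i=F\sqcup F$ and $S_p=F$. For $b$ in the first copy of $F$ we put $h_b(x)=xb$, and for $b$ in the second $h_b(x)=x^{-1}b$.
\end{itemize}
In each case $h_p$ is a principal bundle for a torus $A_i$, of dimension $0$, $1$ or $\operatorname{rank}U$ respectively. So its vertical spaces are identified with a fixed Euclidean space $V_i$. For a Euclidean space $V$, let $Z(V)$ be the manifold of orthogonal complex structures on $V$, with the complex structure it gets by sending each one to its $(0,1)$-space.

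\begin{definition}[Warped structures]
Choose a subtorus $B_0\subset M_0$ and a constant orthogonal complex structure on $Y_0=M_0/B_0$, and let $\pi_0:M_0\to Y_0$ be the projection. For $i=1,\ldots,m$ in turn, choose a holomorphic map $\phi_i:Y_{i-1}\to P_i$. Let $Y_i\to Y_{i-1}$ be the holomorphic bundle with fiber $S_{\phi_i(y)}$ over $y$, and define
$$\pi_i:M_0\times\cdots\times M_i\to Y_i,\qquad \pi_i(x',x_i)=\big(y,\,h_{\phi_i(y)}(x_i)\big),\quad y=\pi_{i-1}(x').$$
The vertical spaces of $\pi_m$ are identified with $V_B=\operatorname{Lie}(B_0)\oplus V_1\oplus\cdots\oplus V_m$. Finally choose a holomorphic map $j_B:Y_m\to Z(V_B)$. Let $J$ be equal to $j_B\circ\pi_m$ on the vertical spaces, and be the lift of the complex structure of $Y_m$ on their orthogonal complements. We call $J$ a \emph{warped structure}.
\end{definition}

\begin{theorem}\label{T2}
Every warped structure is an orthogonal complex structure. Conversely, every orthogonal complex structure on the space $M$ in \eqref{prod} is a warped structure for some ordering of $M_1,\ldots,M_m$.
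\end{theorem}

Constant maps $\phi_i$ and $j_B$ give the Calabi--Eckmann and Samelson structures, and the case $m=0$ gives the tori of \cite{WYaZ}. On $S^3\times S^3$ the map $\phi_2:\C P^1\to\C P^1$ is an arbitrary rational function, so the space of orthogonal complex structures has infinitely many components. On a simple group no warping is possible:

\begin{theorem}\label{T3}
On a compact simple Lie group with a bi-invariant metric, every orthogonal complex structure is left invariant or right invariant.
\end{theorem}

These are Samelson's structures, which have flat Bismut connection \cite{WYZ}. We also record the following.

\begin{proposition}\label{P4}
An orthogonal complex structure on $M$ is balanced if and only if $M_1,\ldots,M_m$ are all Hermitian symmetric.
\end{proposition}

The main argument has a parallel in the work of Yang and Zheng \cite{YZ} on flat Gauduchon connections. They use a flat connection to produce a quadratic expression in the torsion whose integral is known from Stokes' theorem, and compare its sign with that value. A remaining case is settled by a Bochner argument with a function $\log(\lambda+\varepsilon)$. On a symmetric space the flat connection is that of the trivial bundle $M\times\mf g$, which contains $TM$, and our expression is a closed semipositive form $\Omega$ that dominates $|\nabla J|^2$. The key step is to integrate not over $M$, but over a family of compact complex submanifolds on which the class of $\Omega$ is known. This produces the torus fibration. Its flat base is then handled by the two steps of \cite{YZ}.

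In \S2 we derive the torsion identity and describe the relevant twistor spaces. In \S3 we construct the torus fibration, and in \S4 we study the irreducible factors. The results above are proved in \S5.

\section{Preliminaries}

Let $(M^n,g)$ be a Hermitian manifold with K\"ahler form $\omega$ and Levi-Civita connection $\nabla$. Let $e$ be a local unitary frame with dual coframe $\varphi$. As in \cite[\S2]{YZ},
$$\nabla e_i=\sum_j\big(\theta_{ij}e_j+\overline{\beta_{ij}}\,\overline{e_j}\big),\qquad \beta_{ij}=\sum_k\overline{T^k_{ij}}\,\varphi_k,\qquad \eta=\sum_i\eta_i\varphi_i=\sum_{i,k}T^k_{ki}\varphi_i ,$$
where $2T^k_{ij}$ are the components of the Chern torsion. One has $\partial\omega^{n-1}=-2\eta\wedge\omega^{n-1}$, and the Chern connection matrix has trace $\operatorname{tr}\theta-\eta+\overline\eta$. The following known identity (compare \cite{Gau}) is the Riemannian counterpart of \cite[Lemma 3.4]{YZ}.

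\begin{lemma}\label{torsion}
With $R_{XY}=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, we have
$$n\ii\ddb\omega^{n-1}=\Big(2|\eta|^2+\sum_{i,j}g(R_{e_ie_j}\overline{e_i},\overline{e_j})\Big)\omega^n .$$
\end{lemma}

\begin{proof}
Choose the frame so that $\theta=0$ at a given point, and put $\chi=\sum_i\overline{e_i}(\eta_i)$. At that point $d\varphi_k=-\sum_j\beta_{jk}\wedge\overline{\varphi_j}$ and $g(R_{XY}\overline{e_i},\overline{e_j})=d\beta_{ij}(X,Y)$. So the curvature sum, which is real, equals $-2\overline\chi=-2\chi$. Also $n\ii\overline\partial\eta\wedge\omega^{n-1}=-(\chi+|\eta|^2)\omega^n$. Now use $\ddb\omega^{n-1}=2(\overline\partial\eta+2\eta\wedge\overline\eta)\wedge\omega^{n-1}$.
\end{proof}

The next lemma is contained in \cite[Proposition 3]{WYaZ}. We prove it by the method of \cite[\S4]{YZ}.

\begin{lemma}\label{flat}
Let $(M^n,g)$ be a compact Hermitian manifold with flat Levi-Civita connection. If $M$ has a holomorphic $n$-form $s\not\equiv0$, then $g$ is K\"ahler.
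\end{lemma}

\begin{proof}
Integrating Lemma \ref{torsion} gives $\eta=0$, so $d\omega^{n-1}=0$. By flatness, the Chern--Ricci form is
$\rho=\ii d\operatorname{tr}\theta=\ii\sum\beta_{ij}\wedge\overline{\beta_{ij}}\geq0$.
For $\lambda=|s|^2$ and $\varepsilon>0$ we have $\ii\ddb\log(\lambda+\varepsilon)\geq\frac{\lambda}{\lambda+\varepsilon}\rho$. Integrating against $\omega^{n-1}$ gives $\beta=0$ on the dense set $\{\lambda>0\}$.
\end{proof}

From now on $M=G/K$ is as in \eqref{prod}, with $G=M_0\times\prod G_i$, each $G_i$ simply connected, and $K=\prod K_i$. Write $\mf g=\mf k\oplus\mf p$ for the \emph{complexified} Cartan decomposition and $\tau$ for the involution. A bar denotes conjugation with respect to the Lie algebra of $G$. The metric comes from a bilinear form $\langle\,,\rangle$ on $\mf g$ that is invariant under $G$ and $\tau$ and positive on real vectors. The curvature is $R_{XY}=-\operatorname{ad}[X,Y]$.

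An orthogonal almost complex structure is integrable if and only if $\nabla_X$ preserves $T^{0,1}$ for all $X\in T^{0,1}$. In that case, at each point the $(0,1)$-space $\mf m\subset\mf p$ satisfies
\begin{equation}\label{gray}
[[\mf m,\mf m],\mf m]\subset\mf m .
\end{equation}
We describe the solutions of \eqref{gray} following Burstall and Rawnsley \cite{BR}, with a proof that covers outer and flat factors.

For a $\tau$-stable parabolic subalgebra $\mf q\subset\mf g$, let $\mf u=\mf q^\perp$ be its nilradical, and put
$$\mf l=\mf q\cap\overline{\mf q},\qquad \mf a=\mf l\cap\mf p,\qquad \mf w=\mf u\cap\mf p .$$
Call $\mf q$ \emph{admissible} if $\mf a$ is central in $\mf l$ and $\mf u=\mf w+[\mf w,\mf w+\mf a]$. Nilpotent elements are understood to lie in $[\mf g,\mf g]$.

\begin{lemma}\label{alg}
Let $\mf m\subset\mf p$ be an isotropic subspace of half the dimension which satisfies \eqref{gray}. Then $\mf m=\mf w\oplus\mf a'$ for a unique admissible $\mf q$ and a unique isotropic subspace $\mf a'\subset\mf a$ of half the dimension.
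\end{lemma}

\begin{proof}
By \eqref{gray}, $\mf s=\mf m+[\mf m,\mf m]$ is a $\tau$-stable isotropic subalgebra. A semisimple subalgebra of $\mf g$ is conjugate to one defined over $\R$, so it is not isotropic. Thus $\mf s$ is solvable, and its nilpotent elements form a $\tau$-stable ideal $\mf v\supset[\mf s,\mf s]$. By Borel and Tits \cite{BT}, there is a parabolic $\mf q$ which contains the normalizer of $\mf v$, has $\mf v\subset\mf u$, and is stable under all automorphisms preserving $\mf v$.

Since $\mf m\subset\mf q\cap\mf p$, taking orthogonal complements in $\mf p$ gives $\mf w\subset\mf m$. So $\mf m=\mf w\oplus\mf a'$, where $\mf a'$ is its own orthogonal complement in $\mf a$. As $\mf v\cap\mf l=0$, the space $\mf a'$ is abelian and has no nonzero nilpotent element. The nilpotent part of an element of $\mf a'$ lies in $\mf a$ and commutes with $\mf a'$. It is therefore orthogonal to $\mf a'$, so it lies in $\mf a'$ and vanishes. Hence $\mf a'$ acts semisimply, and $\mf l$ is the orthogonal direct sum of the centralizer of $\mf a'$ and $[\mf a',\mf l]$. The space $[\mf a',\mf l]\cap\mf p$ is orthogonal to $\mf a'$, so it lies in $\mf a'$ and is zero. Thus $[\mf a',\mf a]=0$, and $\mf a=\mf a'\oplus\overline{\mf a'}$ is abelian. By invariance of the form, $\mf a$ is central in $\mf l$.

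Adding $\mf a+\mf u$ to a Borel subalgebra of $\mf l\cap\mf k$ gives a $\tau$-stable Borel subalgebra of $\mf g$. Replace $\mf q$ by the parabolic containing it whose Levi factor has as simple roots those $\alpha$ with $\mf g_\alpha\subset\mf k$. This does not change $\mf a$ or $\mf w$, and $\mf a$ remains central. Now $\mf w+[\mf w,\mf w+\mf a]$ is an ideal of $\mf q$ inside $\mf u$. For every other simple root $\alpha$ it contains $X_\alpha-\tau X_\alpha\neq0$, hence the root vector $X_\alpha$. So it equals $\mf u$, and $\mf q$ is admissible.

Finally, $\mf w$ is the set of nilpotent elements of $\mf m$, and $\mf w+\mf a=\mf w^\perp\cap\mf p$. So $\mf m$ determines $\mf u$, and hence $\mf q$.
\end{proof}

Fix an admissible $\mf q$. Let $L\subset G$ be its stabilizer, $H=L\cap K$, and $V$ the space of real points of $\mf a$. Since $\mf q\cap\mf k$ is parabolic in $\mf k$, the orbit $\Oc=K/H$ is a flag manifold and a complex submanifold of $G/L$. In particular $H$ is connected and $\dim V=\operatorname{rank}G-\operatorname{rank}K$. We have two fibrations
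$$M=G/K\ \stackrel{\varpi}{\longleftarrow}\ G/H\ \longrightarrow\ G/L .$$
The second is a principal bundle for the torus $A=L/H$, whose Lie algebra is $V$. For $x=gK$ put $\Oc_x=g\Oc$. Then $G/H=\{(x,z):z\in\Oc_x\}$. All these objects split along the factors of $M$. In particular $A=M_0\times\prod A_i$, and $A_i$ is trivial exactly when $M_i$ is inner.

The map $(k\mf q,\mf a')\mapsto k(\mf w\oplus\mf a')$, $k\in K^{\C}$, is a holomorphic embedding of $\Oc\times Z(V)$ into the Grassmannian of $\mf p$. It is injective by Lemma \ref{alg}. It is an immersion on each factor, and a maximal torus of $H$ acts with nonzero weights on $T\Oc$ and trivially on $TZ(V)$, so it is an immersion. There are finitely many $K$-orbits of $\tau$-stable parabolics, and the admissible ones have disjoint compact images.

Since $M$ is connected, an orthogonal complex structure $J$ therefore involves just one orbit. It is given by a smooth section $\sigma$ of $\varpi$ and a smooth map $j:M\to Z(V)$. Write
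$$\sigma(x)=(x,\zeta(x)),\qquad f=(\zeta,j):M\to G/L\times Z(V).$$
Conversely, any such pair $(\sigma,j)$ defines an orthogonal almost complex structure. We have a splitting $T_xM=V_x\oplus\Hc_1\oplus\cdots\oplus\Hc_m$ into $J$-invariant subspaces. Here $V_x\cong V$ carries the structure $j(x)$, and $\Hc_i\subset TM_i$ has $(0,1)$-space $\mf w_i$.

\begin{lemma}\label{hol}
Let $J$ be defined by $(\sigma,j)$.
\begin{itemize}
\item[(i)] $J$ is integrable if and only if $df$ is complex linear.
\item[(ii)] The map $T_xM\to T_{\zeta(x)}(G/L)/T_{\zeta(x)}\Oc_x$ induced by $d\zeta$ is complex linear and onto, with kernel $V_x$.
\end{itemize}
\end{lemma}

\begin{proof}
Lift $\sigma$ locally to $G$, and let $\vartheta_{\mf k}+\vartheta_{\mf p}$ be the pullback of the Maurer--Cartan form. In this frame $\nabla=d+\operatorname{ad}\vartheta_{\mf k}$, and the $(1,0)$-part of $d\zeta$ is $\vartheta_{\mf k}+\vartheta_{\mf p}$ modulo $\mf q$. Since $T\Oc=\mf k/(\mf k\cap\mf q)$, this gives (ii). Let $X\in T^{0,1}$, so that $\vartheta_{\mf p}(X)\in\mf q$. Because $\Oc\times Z(V)$ is immersed, $\nabla_X$ preserves $T^{0,1}$ exactly when $\vartheta_{\mf k}(X)\in\mf q$ and $dj(X)$ has no $(1,0)$-part. This gives (i).
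\end{proof}

\section{The fibration by flat tori}

In this section and the next, $J$ is an orthogonal complex structure on $M$. Let $\Omega$ be the pullback under $f$ of an integral K\"ahler form on $G/L\times Z(V)$. Only the Hermitian symmetric factors have $H^2(M_i;\R)\neq0$. So $[\Omega]$ is the sum of a class pulled back from these factors and the class of a constant rational $2$-form $\gamma$ on $M_0$. Regard $\gamma$ as a form on $A$. Its kernel $V_B\subset V$ is the Lie algebra of a subtorus
$$B=B_0\times A_1\times\cdots\times A_m .$$

\begin{proposition}\label{tori}
We have $V_B\subset\ker df$ everywhere, with equality on a dense open set. Consequently $\sigma(M)$ is $B$-invariant, $B$ acts freely on $M$, and $f$ is constant on the orbits.
\end{proposition}

\begin{proof}
Write $\dim V=2r$. Let $x$ be a regular value of the map $M\times A\to M$, $(y,a)\mapsto\varpi(\sigma(y)a)$. Then $\zeta$ is transversal to $\Oc_x$. So the component $\Sigma$ of $\zeta^{-1}(\Oc_x)$ through $x$ is a compact complex submanifold, of dimension $r$ by Lemma \ref{hol}(ii). The equation $\varpi(\sigma(y)\xi(y))=x$ defines a smooth map $\xi:\Sigma\to A$.

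On $\Sigma$, the projection to each inner factor is constant, and the projection to $M_0$ is a constant minus the $M_0$-component of $\xi$. Hence $[\Omega]|_\Sigma=\xi^*[\gamma]$. By Stokes' theorem, every constant form $\psi$ on $A$ of degree $2(r-k)$ satisfies
\begin{equation}\label{int1}
\int_\Sigma\Omega^k\wedge\xi^*\psi=\deg\xi\int_A\gamma^k\wedge\psi .
\end{equation}

Let $d$ be the generic rank of $f|_\Sigma$. Over a connected Zariski open subset of the projective variety $f(\Sigma)$, the map $f|_\Sigma$ is a smooth fiber bundle. Let $\Phi$ be any of its fibers, lying over a point $(z,j_0)$. As $\psi$ is closed, integration along the fibers gives
\begin{equation}\label{int2}
\int_\Sigma\Omega^d\wedge\xi^*\psi=\kappa\int_\Phi\xi^*\psi ,
\end{equation}
where $\kappa>0$ is the volume of $f(\Sigma)$. The set $\sigma(\Phi)$ lies in the $A$-orbit over $z$. So $T_y\Phi\subset V_y$, the differential of $\xi$ is $-\mathrm{id}$ on $T_y\Phi$, and $\xi$ embeds $\Phi$ holomorphically in the complex torus $(A,j_0)$.

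Let $\omega_0$ be the K\"ahler form of this torus. For $\psi=\omega_0^{r-d}$ the right side of \eqref{int2} is positive. By \eqref{int1}, $\deg\xi\neq0$ and $\gamma^d\neq0$. Since $\Omega^{d+1}$ vanishes on $\Sigma$, \eqref{int1} also gives $\gamma^{d+1}=0$. Thus $\dim V_B=2(r-d)=\dim_\R\Phi$.

Let $0\neq v\in V_B$, and let $\omega_1$ be the pullback of $\omega_0$ under the orthogonal projection to $\{v,j_0v\}^\perp$. The top degree form $\gamma^d\wedge\omega_1^{r-d}$ is annihilated by $v$, so it is zero. By \eqref{int1} and \eqref{int2}, $\int_\Phi\xi^*\omega_1^{r-d}=0$. The integrand is nonnegative, so it vanishes, and $v$ is tangent to $\Phi$ at every point. Hence $T\Phi=V_B$.

Such fibers $\Phi$ are dense in $\Sigma$, so $df(V_B)=0$ at $x$. By Sard's theorem this holds everywhere. At $y\in\Phi$ we have $\ker df_y\subset T_y\Sigma$, so $\ker df_y=V_B$. Since $f$ is holomorphic, this equality holds on a dense open set. Finally, $d\zeta(V_B)=0$ means that the vector fields generating the action of $B$ on $G/H$ are tangent to the compact submanifold $\sigma(M)$.
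\end{proof}

By continuity, $V_B$ defines a holomorphic subbundle of $TM$. So $Y=M/B$ is a complex manifold, and $M\to Y$ is a holomorphic submersion. The orthogonal complement $V_C$ of $V_B$ in $V$ is $J$-invariant. It is the tangent space of the flat torus $C=M_0/B_0$.

\begin{lemma}\label{base}
The restriction of $J$ to $V_C$ is constant.
\end{lemma}

\begin{proof}
Let $\dim V_C=2c>0$. The map $f$ descends to a generically finite map on $Y$, so $Y$ is Moishezon. The projection $Y\to C$ is a smooth fiber bundle. Its fibers are quotients of $M_1\times\cdots\times M_m$ by a connected torus, hence simply connected. They are complex submanifolds, with tangent spaces $\bigoplus\Hc_i$.

Thus $H^1(Y;\C)=H^1(C;\C)$. Hodge decomposition holds on Moishezon manifolds, so this space has a basis consisting of closed holomorphic $1$-forms $s_1,\ldots,s_c$ and their conjugates. These forms vanish on the fibers, so they are pulled back from $C$. Put $s=s_1\wedge\cdots\wedge s_c$. The class of $s\wedge\overline s$ on $C$ is nonzero, so $s\neq0$ on a dense open subset of $Y$.

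On that subset the $s_i$ span the $(1,0)$-forms of $J|_{V_C}$. By continuity, $J|_{V_C}$ depends only on the point of $C$. It defines an orthogonal almost complex structure on $C$, which is integrable because it is a quotient of that of $Y$. Now apply Lemma \ref{flat} to $C$ and $s$.
\end{proof}

\section{The irreducible factors}

A \emph{slice} is a copy of $M_i$, $i\geq1$, obtained by fixing the other coordinates. Along a slice, $\sigma$ gives a section of $G_i/H_i\to M_i$.

\begin{lemma}\label{list}
Each $M_i$ is Hermitian symmetric, an odd dimensional sphere, or a simple group. In the first case $J$ restricts to an invariant complex structure on the slices.
\end{lemma}

\begin{proof}
If $M_i$ is inner, then $TM_i=\Hc_i$. The slices are complex submanifolds, and the theorem of \cite{BMGR} applies. By Cartan's classification \cite{Hel}, the outer spaces other than groups and odd spheres are
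$$\frac{SU(k)}{SO(k)}\ (k\geq3),\quad \frac{SO(p+q)}{SO(p)\times SO(q)}\ (p,q\geq3\text{ odd}),\quad \frac{E_6}{Sp(4)/\Z_2},\quad \frac{SU(2k)}{Sp(k)}\ (k\geq3),\quad \frac{E_6}{F_4}.$$

The section makes $\pi_2(M_i)$ a subgroup of $\pi_2(G_i/H_i)$, which injects into the free abelian group $\pi_2(G_i/L_i)$. The first three spaces have $\pi_2=\Z_2$, so they do not occur.

Let $M_i=SU(2k)/Sp(k)$ with $k\geq3$. The involution reverses the Dynkin diagram, so it fixes only one simple root. Hence $[L_i,L_i]$ lies in a root subgroup $SU(2)\subset K_i$, and $H_i/[L_i,L_i]$ is a torus. Since $H^2(M_i;\Z)=0$, the section lifts to $G_i/[L_i,L_i]$. This gives a section $s$ of $W=SU(2k)/SU(2)\to M_i$. With $\Z_2$ coefficients we have \cite{MT}
$$H^*(W)=\Lambda(x_5,x_7,x_9,\ldots,x_{4k-1}),\qquad Sq^2x_7=x_9,\qquad H^*(M_i)=\Lambda(y_5,y_9,\ldots,y_{4k-3}).$$
As $H^7(M_i)=0$, we get $s^*x_9=Sq^2s^*x_7=0$. So $s^*$ is not onto in degree $9$, which is impossible for a section.

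Let $M_i=E_6/F_4$, and consider $S^9=Spin(10)/Spin(9)\subset M_i$. Under $Spin(9)$ the isotropy representation of $F_4$ splits as $\R\oplus\R^9\oplus\R^{16}$, the last summand being the spin representation. So $TM|_{S^9}$ is stably isomorphic to the real spinor bundle of $S^9$. By \cite{ABS}, this bundle represents the nonzero element of $\widetilde{KO}(S^9)=\Z_2$. Since $\widetilde K(S^9)=0$, $M$ is not even almost complex.
\end{proof}

Fix a slice, and let $S\subset G_i/L_i$ be its image under the $i$-th component $\zeta_i$ of $\zeta$. By Pro\-po\-si\-tion \ref{tori} and Lemma \ref{hol}, $S=M_i/A_i$ is a compact complex submanifold, and
\begin{equation}\label{trans}
S\text{ meets each }\Oc_x,\ x\in M_i,\text{ transversally and only at }\zeta_i(x).
\end{equation}
Indeed, if $\zeta_i(y)\in\Oc_x$, then $x$ lies in the $A_i$-orbit of $y$, so $\zeta_i(y)=\zeta_i(x)$. The bundle $M_i\to S$ is the restriction of $G_i/H_i\to G_i/L_i$. We now show that $\zeta_i$ is a standard fibration on the slice.

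For $M_i=S^{2k+1}$ we have $\mf g_i=\Lambda^2\C^{2k+2}$. At $x$, the space $\mf w$ is $x\wedge E$ for an isotropic $k$-plane $E\subset x^\perp$, and admissibility gives $\mf u=E\wedge E^\perp$. So $G_i/L_i$ is the manifold of isotropic $k$-planes in $\C^{2k+2}$, and $\Oc_x=\{E:E\perp x\}$. Each $E$ lies in exactly two maximal isotropic subspaces $N$ and $N'$, one from each family, and both depend holomorphically on $E$.

\begin{lemma}\label{sphere}
If $M_i=S^{2k+1}$, then one of $N$, $N'$ is constant on $S$.
\end{lemma}

\begin{proof}
The line bundles $\Lambda=N/E$ and $N'/E$ are dual to each other. Their sum is the complexification of the real plane bundle $(E+\overline E)^\perp$, whose unit circle bundle is $S^{2k+1}\to S$. By the Gysin sequence, $c_1(\Lambda)$ generates $H^2(S;\Z)\cong\Z$. Since $S$ is projective, we may exchange $N$ and $N'$ if necessary and assume that $\Lambda$ is ample.

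At a point $E\in S$, choose a unit vector $\epsilon\perp E+\overline E$ with $N=E\oplus\C\overline\epsilon$. A tangent vector $W\in T_ES$ is a linear map $E\to\C\overline\epsilon\oplus\C\epsilon\oplus\overline E$. Call its three components $\alpha_+(W)$, $\alpha_-(W)$ and $\delta(W)$. Then $\alpha_+$ is a smooth bundle map $TS\to E^*\otimes\Lambda$.

The squared norms of the second fundamental forms of $E$ and $N$ are $|\alpha_+|^2+|\alpha_-|^2+|\delta|^2$ and $2|\alpha_-|^2+|\delta|^2$. So the curvature of $\Lambda=\det N\otimes\det E^*$ is $|\alpha_+|^2-|\alpha_-|^2$.

The real unit vectors orthogonal to $E$ are $(e^{\ii u}\epsilon+e^{-\ii u}\overline\epsilon)/\sqrt2$ with $u\in\R$. So \eqref{trans} says that $\alpha_++t\alpha_-:T_ES\to E^*$ is invertible whenever $|t|=1$. The number of zeros of $\det(\alpha_++t\alpha_-)$ in the unit disc is therefore independent of $\epsilon$ and of $E$.

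The curvature of $\Lambda$ differs from a positive form by $\ii\ddb$ of a function. At a suitable extremum of that function it is positive definite. There $|\alpha_+(W)|>|\alpha_-(W)|$ for all $W\neq0$, so the number of zeros is $0$. Hence $\alpha_+$ is invertible everywhere, and
$$c_1(S)=c_1(E^*)+k\,c_1(\Lambda)=c_1(N^*)+(k+1)\,c_1(\Lambda).$$
Here $c_1(N^*)=a\,c_1(\Lambda)$ with $a\geq0$, since $N^*$ is globally generated. By Kobayashi and Ochiai \cite{KO}, a compact complex $k$-fold with $c_1\geq(k+1)c_1(\Lambda)$ for an ample $\Lambda$ is $\C P^k$. So $a=0$, and $N$ is constant.
\end{proof}

For a group $M_i=U=(U\times U)/U$, a $\tau$-stable parabolic consists of two copies of a parabolic of $U$. It is admissible exactly when these are Borel subalgebras. So $G_i/L_i=F\times F$ and $\Oc_x=\{(xb,b):b\in F\}$.

We use an observation that also appears in Kumar \cite{Kum}. For a compact K\"ahler manifold $X$, let $I(X)$ be the kernel of $\operatorname{Sym}^2H^2(X;\R)\to H^4(X;\R)$. By Borel's description of $H^*(F)$, the space $I(F)$ is spanned by $q=\sum c_k^2$ for a suitable basis $c_k$ of $H^2(F;\R)$. If $\psi:X\to F$ is holomorphic and not constant, then $\psi^*q$ is a nonzero element of $I(X)$. Being a sum of squares, it determines the subspace $\psi^*H^2(F;\R)$ as its support.

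\begin{lemma}\label{group}
If $M_i=U$, then one of the projections $p_1,p_2:S\to F$ is constant.
\end{lemma}

\begin{proof}
Consider the fibration $U\to S\to BA_i$. Since $H^1(U)=H^2(U)=0$ and $b_3(U)=1$, its spectral sequence shows that $H^2(S)=H^2(BA_i)$ and $\dim I(S)\leq1$. The bundle $U\to S$ comes from $F\times F$, so $H^2(S)=p_1^*H^2(F)+p_2^*H^2(F)$.

Suppose that neither projection is constant. Then $p_1^*q$ and $p_2^*q$ are nonzero and proportional, so $p_1^*H^2(F)=p_2^*H^2(F)=H^2(S)$. Thus a K\"ahler class of $S$ is pulled back by each projection. As $\dim S=\dim F$, both projections have degree at least one.

The diagonal $\Delta$ of $F\times F$ is homologous to the sum of the products $X_w\times X^w$ of opposite Schubert varieties. Each product meets $S$ nonnegatively, because $F\times F$ is homogeneous. Two of them are the fibers of the two projections. Therefore $S\cdot\Delta\geq\deg p_1+\deg p_2\geq2$. But $\Delta$ is $\Oc_x$ for $x$ the identity, so $S\cdot\Delta=1$ by \eqref{trans}. This is a contradiction.
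\end{proof}

By dimension, $S$ is the space of hyperplanes in a fixed maximal isotropic subspace in the sphere case, and is $F\times\{b\}$ or $\{b\}\times F$ in the group case. So on every slice $\zeta_i$ is a standard fibration $h_p$.

In each of the last two lemmas the alternatives are closed conditions and exclude each other. Hence the same alternative holds on all slices. The parameter $p$ is then given by $\zeta_i$ followed by one of $N,N',p_1,p_2$. It defines a \emph{holomorphic} map
$$\phi_i:M\to P_i ,$$
which is $B$-invariant and does not depend on $x_i$. For a Hermitian symmetric factor, $\phi_i$ is constant.

\section{The classification}

Form a directed graph on $\{1,\ldots,m\}$, with an edge $l\to i$ if $\phi_i$ is not constant on some slice $M_l$. On such a slice $\phi_i$ induces a holomorphic map $M_l/A_l\to P_i$. It is constant exactly when it pulls back a K\"ahler class to zero. So if $l\to i$, then $\phi_i$ is nonconstant on every slice $M_l$.

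\begin{lemma}\label{order}
The graph has no directed cycle.
\end{lemma}

\begin{proof}
Take a shortest cycle. It has length at least two. It contains no Hermitian symmetric factor, since no edge ends at one. We count $S^3$ as a group.

Since $I(\C P^k)=0$ for $k\geq2$, no edge goes from a sphere to a group. So the cycle consists only of spheres or only of groups. A nonconstant holomorphic map from $\C P^k$ is finite. A nonconstant holomorphic map $\psi:F\to F'$ between full flag manifolds of simple groups is also finite. Indeed, $\psi^*q'$ is a nonzero multiple of $q$, so $\psi^*$ is onto in degree two, and $\psi$ contracts no curve. Thus all maps belonging to edges of the cycle are finite.

Let $l\to i\to k$ be consecutive edges, where possibly $k=l$. By minimality, $\phi_k$ does not depend on $x_l$. Fix all coordinates except $x_l$ and $x_i$, so that $\phi_k$ becomes a map on $M_i$ alone. By finiteness, the connected components of its fibers are the fibers of $h_p$, for each value $p=\phi_i(x_l)$. But the fibers of $h_p$ determine $p$ up to finitely many choices: a Hopf fibration determines the linear complex structure up to sign, and a maximal torus lies in finitely many Borel subgroups. So $\phi_i$ does not depend on $x_l$, a contradiction.
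\end{proof}

We can now prove Theorem \ref{T2}. Let $J$ be an orthogonal complex structure. By Lemma \ref{order} we may order the factors so that $\phi_i$ depends only on $x_0,\ldots,x_{i-1}$. By Lemma \ref{base}, $Y_0=C$ is a flat complex torus and $M\to Y_0$ is holomorphic.

Suppose that $Y_{i-1}$ and $\pi_{i-1}$ have been constructed. Suppose also that the fibers of $\pi_{i-1}$ are the orbits of $B_0\times A_1\times\cdots\times A_{i-1}$, and that the induced submersion $M\to Y_{i-1}$ is holomorphic. Then $\phi_i$ descends to a holomorphic map on $Y_{i-1}$, and defines
\begin{equation}\label{tower}
Y_i=\{(y,z)\in Y_{i-1}\times G_i/L_i:\ z\in S_{\phi_i(y)}\}.
\end{equation}
The map $\pi_i=(\pi_{i-1},\zeta_i)$ has the same two properties, so the induction continues. At the end $Y_m=M/B$, and $j|_{V_B}$ descends to a holomorphic map $j_B$. Hence $J$ is a warped structure.

Conversely, start with the data of a warped structure. Embed $S_p$ in $G_i/L_i$ as in \S4, and $Y_i$ as in \eqref{tower}. Then $h_p(x_i)\in\Oc_{x_i}$, so the maps $\zeta_i=h_{\phi_i}(x_i)$ define a section $\sigma$. Let $j$ be the sum of $j_B\circ\pi_m$ and the complex structure of $Y_0$. Let $J$ be the orthogonal almost complex structure defined by $(\sigma,j)$.

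For fixed $x_i$, the point $h_p(x_i)$ is holomorphic in $p$. For fixed $p$, the differential $dh_p$ kills $V_i$. It is complex linear on $\Hc_i$ by the computation in Lemma \ref{hol}(ii), because $S_p$ is a complex submanifold of dimension complementary to $\Oc_{x_i}$. By induction on $i$, $d\pi_m$ is complex linear. So $J$ is the given warped structure. Moreover $f$ is $\pi_m$ followed by a holomorphic map, so $J$ is integrable by Lemma \ref{hol}(i). This proves Theorem \ref{T2}.

The condition in Theorem \ref{T1} is necessary by Lemma \ref{list}. If it holds, take $B_0=M_0$ and constant maps $\phi_i$. Then $V_B$ has even dimension, and any constant $j_B$ gives a warped structure. This proves Theorem \ref{T1}.

For Theorem \ref{T3} we may assume that the group is simply connected, of rank $2r$. By Theorem \ref{T2}, $J$ is given by one standard fibration and a holomorphic map $j_B:F\to Z(\R^{2r})$. If $j_B$ is constant, then $J$ is left invariant when $h_b(x)=xb$, and right invariant when $h_b(x)=x^{-1}b$.

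Suppose that $j_B$ is not constant, and let $Q$ be the pullback of the universal quotient bundle, of rank $r$. It is globally generated, with $c_1(Q)\neq0$ and $c(Q)c(Q^*)=1$. Also $c_r(Q)=0$, because $Q$ is trivial as a real bundle. So its last nonzero Chern class $c_k(Q)$ has $1\leq k\leq r-1$ and square zero. This class is a nonnegative combination of Schubert classes. Hence the Schubert class of some Weyl group element $w$ of length $k$ has square zero. Equivalently, $w\not\leq w_0w$ in the Bruhat order, where $w_0$ is the longest element.

This is impossible, as a special case of the results on effective good divisibility in \cite{MOS,HLL}. Here is a direct argument. In type $A_{2r}$, the Bruhat order can be tested on the Grassmannians of $\C^{2r+1}$, where two Schubert classes of total codimension at most $2r$ have nonzero product. In the other types, the Coxeter number $h$ is even, $h/2\geq2r-2\geq2k$, and $w_0$ has a reduced word $c^{h/2}$ for a suitable Coxeter element $c$. Deleting $k$ suitable letters gives a reduced word for $w_0w$. At least $k$ copies of $c$ remain intact, so $w\leq w_0w$. This proves Theorem \ref{T3}.

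Finally, integrating Lemma \ref{torsion} on $M$ gives
$$2\int_M|\eta|^2\,\omega^n=\int_M\sum_{i,j}\big|[e_i,e_j]\big|^2\,\omega^n .$$
So $J$ is balanced exactly when $[\mf m,\mf m]=0$ at every point. If all of $M_1,\ldots,M_m$ are Hermitian symmetric, this holds by Lemma \ref{list}. Conversely, if it holds, then $\mf a'$ commutes with $\mf w$ and $\mf l$, and with $\mf u$ by admissibility. So $\mf a'$ is central in $\mf g$, and so is $\mf a=\mf a'\oplus\overline{\mf a'}$. Thus every $M_i$ is inner, hence Hermitian symmetric by Lemma \ref{list}. This proves Proposition \ref{P4}.

\end{document}
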